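# Normal surface singularities and the rigidity conjecture on the vanishing of cotangent cohomology

Claude

*Autonomous unpublished manuscript*

## Abstract

A singularity with local ring $S$ is rigid if all its deformations are trivial, that is, if the André-Quillen cohomology module $\mathrm D^1(S\,|\,k,S)$ is zero. Rigid normal singularities exist in every dimension at least three, and a long-standing conjecture asserts that there are none in dimension two. We prove this conjecture over algebraically closed fields of every characteristic, and for complex analytic germs. More generally, if $S$ is the local ring of a closed point of a normal surface and $\mathrm D^1(S\,|\,k,M)=0$ for a single nonzero maximal Cohen-Macaulay module $M$, then $S$ is regular. In particular, the Kähler differentials of a singular normal surface never generate its reflexive differentials. These results follow from sharp lower bounds for the length of $\mathrm D^1(S\,|\,k,M)$. The proof combines local duality with a Riemann-Roch count of logarithmic forms on a resolution, from which the canonical class cancels.

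## Table of Contents

**Introduction**

The cotangent complex measures the distance between a commutative algebra and a smooth one. An algebra $S$ of finite type over a field $k$ is smooth precisely when the functor $\mathrm D^1(S\,|\,k,-)$ of André-Quillen cohomology vanishes. It is locally complete intersection precisely when $\mathrm D^2(S\,|\,k,-)$ vanishes [2], [15], [21]. Avramov [6] extended the homological form of the second criterion to all homomorphisms of noetherian rings. He also proved Quillen's conjecture that, for maps of finite flat dimension, vanishing in all high degrees suffices. Briggs and Iyengar [9] showed that vanishing in one degree is enough, and Schürg [25] has recently treated Quillen's companion conjecture in positive characteristic. In all these criteria the coefficients range over every module.

Deformation theory provides only one module of coefficients. The elements of $T^1(S)=\mathrm D^1(S\,|\,k,S)$ classify the deformations of $S$ over the dual numbers, and $S$ is *rigid* if this module is zero. For a complete intersection, $T^1(S)$ is the cokernel of a Jacobian matrix, so rigidity implies smoothness. Outside that class the following facts are classical, in characteristic zero:

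- Every dimension at least three carries rigid normal singularities, for instance the isolated quotient singularities (Schlessinger [24]).
- Dimension two carries rigid singularities that are not normal (Rim [22]).
- A normal surface singularity is not rigid if it can be smoothed, as happens for rational singularities (Artin [4]) and in embedding dimension at most four (Schaps [23]). Many normal surface singularities cannot be smoothed (Mumford [18], Pinkham [20]).

These results, which date from the 1970s, left open whether a singular point of a normal surface can be rigid. The conjecture that it cannot is recorded by Greuel, Lossen, and Shustin [12, Ch. II], and in Greuel's survey [11].

We prove the conjecture, with no restriction on the characteristic or on the singularity. The proof is quantitative. If a normal surface singularity has multiplicity $e$ and Cohen-Macaulay type $t$, then $T^1$ has dimension at least $2(t-1)$. If it is Gorenstein, that dimension is at least $e-1$. Both bounds are attained.

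The ring can be replaced, as module of coefficients, by any nonzero maximal Cohen-Macaulay module. Taking the canonical module, we find that a normal surface is smooth as soon as its Kähler differentials map onto their double dual. This is the two-dimensional analogue of the statement conjectured for curves by Berger [8] (cf. [13]). For complete intersections it is due to Lipman [16].

The argument has three steps.

1. Local duality identifies the dual of $\mathrm D^1(S\,|\,k,M)$ with the cokernel of a map from twisted Kähler differentials to twisted forms on the punctured spectrum. This description goes back to Schlessinger [24]. It was used by Behnke and Knörrer [7] for rational singularities, and by Wahl [27] for Gorenstein ones.
2. On a resolution, the sections of a vector bundle that do not vanish along the cycle of the maximal ideal are bounded from below by an Euler characteristic. For line bundles this follows from Kato's Riemann-Roch formula [14] and a comparison of first cohomology groups that appears in work of Okuma, Watanabe, and Yoshida [19].
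3. We apply that bound to twists of the bundle of *logarithmic* one-forms. The canonical class drops out of the Euler characteristic, and each remaining term is nonnegative. One obtains more forms than the Kähler differentials can supply.

The third step is the new one, and it explains why no control over the geometric genus or the resolution graph is needed.

As in the conjecture, rigidity refers here to deformations over all bases, including nonreduced ones. We do not prove that the base of the semiuniversal deformation has positive dimension. Nothing is claimed about the counterparts of the conjecture in dimensions zero and one.

## 1. Vanishing theorems

Unless otherwise stated, $k$ is an algebraically closed field of arbitrary characteristic. The ring $(S,\mathfrak m)$ is a normal local domain of dimension two, obtained by localizing a finitely generated $k$-algebra at a maximal ideal.

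The ring $S$ is Cohen-Macaulay and has a canonical module $\omega$. The scheme $U=\operatorname{Spec}S\smallsetminus\{\mathfrak m\}$ is regular, so $\Omega=\Omega_{S/k}$ is locally free of rank two on $U$. We write $\ell$ for length, $\mu$ for minimal number of generators, and $(-)^*$ for $\operatorname{Hom}_S(-,S)$. We let $e$ denote the multiplicity of $S$, and set
$$n=\mu(\mathfrak m)=\mu(\Omega).$$

A *maximal Cohen-Macaulay* module is a nonzero finitely generated $S$-module $M$ of depth two. It is torsion-free, is locally free on $U$, and satisfies $M=\Gamma(U,M)$. Its *type* is the number $\dim_k\operatorname{Ext}^2_S(k,M)$.

(1.1) VANISHING THEOREM. *The following conditions are equivalent*:

(i) $S$ *is regular.*

(ii) $\mathrm D^1(S\,|\,k,S)=0$.

(iii) $\mathrm D^1(S\,|\,k,M)=0$ *for some maximal Cohen-Macaulay module* $M$.

(iv) *The canonical map $\Omega\to\Omega^{**}$ is surjective.*

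The implication (ii) $\Rightarrow$ (i) is the algebraic form of the conjecture discussed in the introduction. It also yields the formal and analytic forms.

(1.2) RIGIDITY CONJECTURE. *Let $A$ be a normal local domain of dimension two that is either complete with coefficient field $k$, or the local ring of a germ of a complex analytic space. If $A$ is rigid, then it is regular.*

Both theorems are deduced from the following estimates.

(1.3) THEOREM ON LENGTHS. *If $M$ is a maximal Cohen-Macaulay $S$-module of rank $r$ and type $t$, then*
$$\ell\,\mathrm D^1(S\,|\,k,M)\ \ge\ 2(t-r)$$
*and*
$$\ell\,\mathrm D^1(S\,|\,k,M)\ \ge\ 2re+4(t-r)-nt .$$

There is also a relative statement.

(1.4) THEOREM ON HOMOMORPHISMS. *Let $\varphi\colon R\to B$ be a flat homomorphism of finite type of noetherian rings, whose fibers are geometrically normal of dimension at most two. Then $\varphi$ is smooth if and only if*
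$$\mathrm D^1(B\,|\,R,\,B\otimes_Rk(\mathfrak p))=0\qquad\text{for every }\mathfrak p\in\operatorname{Spec}R .$$

The four theorems are proved at the end of Section 4. We need only the following standard facts on cotangent cohomology (cf. [2], [15], [12, Ch. II]).

(1.5) *Remarks.* Let $A=P/I$, where $P$ is a localization of a polynomial ring in finitely many variables over a field $\kappa$.

(1) For each $A$-module $M$, the module $\mathrm D^1(A\,|\,\kappa,M)$ is the cokernel of
$$\operatorname{Hom}_A(\Omega_{P/\kappa}\otimes_PA,\,M)\longrightarrow\operatorname{Hom}_A(I/I^2,\,M).$$
Its formation therefore commutes with localization and with extension of $\kappa$. It is zero when $A$ is a localization of a smooth $\kappa$-algebra.

(2) Let $P$ be instead a ring of formal or convergent power series, and replace $\Omega_{P/\kappa}$ by the free module on the differentials of the variables. For $M=A$ the cokernel above is the module $T^1(A)$, which classifies the first order deformations of the formal or analytic germ. It does not depend on the presentation. In the algebraic and the analytic case alike, flatness of completion gives $T^1(\widehat A)\cong T^1(A)\otimes_A\widehat A$ for local $A$ with residue field $\kappa$.

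(3) If $R\to B$ is flat and $M$ is a module over the fiber $F=B\otimes_Rk(\mathfrak p)$, then
$$\mathrm D^1(B\,|\,R,M)\cong \mathrm D^1(F\,|\,k(\mathfrak p),M).$$

## 2. Vector bundles on a resolution

The goal of this section is a lower bound for the number of sections of a vector bundle that do not vanish along the exceptional fiber.

(2.1) *The resolution.* By desingularization of surfaces [17], applied to the blow-up of $\mathfrak m$ and followed by further blow-ups of closed points, there is a proper birational morphism $\pi\colon X\to\operatorname{Spec}S$ with these properties:

- $X$ is regular, and $\pi$ is an isomorphism over $U$;
- the reduced closed fiber $E=E_1+\dots+E_s$ is a divisor with simple normal crossings;
- $\mathfrak m\mathcal O_X=\mathcal O_X(-Z)$ for a divisor $Z=\sum_i z_iE_i$, necessarily with all $z_i\ge1$.

We fix $\pi$ and identify $U$ with $X\smallsetminus E$. The $E_i$ are smooth projective curves over $k$. Every closed point of $X$ lies on $E$, and $\Gamma(X,\mathcal O_X)=S$ by normality.

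For a coherent sheaf $\mathcal G$ on $X$, the $S$-module $\mathrm H^1(X,\mathcal G)$ has finite length, denoted $h^1(\mathcal G)$, and $\mathrm H^2(X,\mathcal G)=0$. We abbreviate $\Gamma(X,\mathcal G)$ to $\Gamma(\mathcal G)$. When $\mathcal G$ is locally free we regard $\Gamma(\mathcal G)$ as a submodule of $\Gamma(U,\mathcal G)$.

For a line bundle or divisor $\mathcal L$ we set $\mathcal L\cdot E_i=\deg(\mathcal L|_{E_i})$, and extend by linearity to divisors supported on $E$. We let $K$ be a divisor of the line bundle $\bigwedge^2\Omega_{X/k}$.

An effective divisor on $X$ that contains no $E_i$ is proper and quasi-finite over $\operatorname{Spec}S$. It is therefore finite over $\operatorname{Spec}S$, and in particular affine.

(2.2) LEMMA. *For each finite set $\Sigma$ of closed points of $X$ there is an element $f\in\mathfrak m$ with $\operatorname{div}(f)=Z+C$, where $C$ is an effective divisor that contains no $E_i$ and no point of $\Sigma$.*

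*Proof.* Enlarge $\Sigma$ so that it meets every $E_i$. For $p\in\Sigma$, the elements of $\mathfrak m$ that fail to generate $\mathcal O_X(-Z)$ at $p$ form a proper $k$-subspace. As $k$ is infinite, some $f$ lies outside all these subspaces. □

(2.3) *Remark.* If $G$ is a finitely generated $S$-module and $f\in\mathfrak m$ is such that $G/fG$ has finite length, set
$$e(f;G)=\ell(G/fG)-\ell(0:_Gf).$$
By the snake lemma this number is additive on short exact sequences, and it is zero when $G$ has finite length. Hence it takes the same value on the source and the target of a homomorphism whose kernel and cokernel have finite length.

The next lemma is well known (cf. Wagreich [26] and Abhyankar [1]). We include the proof because the characteristic is arbitrary.

(2.4) LEMMA. *One has $Z\cdot E_i\le0$ for every $i$, as well as $Z\cdot Z=-e$ and $n\le e+1$.*

*Proof.* Take $f$ and $C$ as in (2.2). Since $Z+C$ is principal, $Z\cdot E_i=-C\cdot E_i\le0$.

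By (2.2) again, choose $g\in\mathfrak m$ that generates $\mathcal O_X(-Z)$ at each of the finitely many points of $C\cap E$. Then $(f,g)\mathcal O_X=\mathfrak m\mathcal O_X$, as this holds at every closed point. Each valuation ring between $S$ and its field of fractions dominates a local ring of $X$, so $\mathfrak m$ is integral over $(f,g)$. As $S$ is Cohen-Macaulay, we get $e=\ell(S/(f,g))$.

The map $S/fS\to\Gamma(C,\mathcal O_C)$ is a homomorphism of finitely generated $S$-modules that is bijective over $U$, and $g$ is a nonzerodivisor on both modules. By (2.3),
$$e=\ell(S/(f,g))=\ell(\mathcal O_C/g\mathcal O_C)=C\cdot Z=-Z\cdot Z .$$
Finally, $n-2\le\mu(\mathfrak m/(f,g))\le\ell(S/(f,g))-1=e-1$. □

(2.5) *Riemann-Roch.* Let $\mathcal G$ be locally free of rank $\rho$ on $X$, and let $W$ be an effective divisor supported on $E$. Then
$$\chi(\mathcal G\otimes\mathcal O_W)=\det\mathcal G\cdot W-\frac\rho2\,(W+K)\cdot W .$$

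Indeed, both sides vanish for $W=0$. Replacing $W$ by $W+E_i$ increases the left side by
$$\chi\bigl(\mathcal G(-W)|_{E_i}\bigr)=\det\mathcal G\cdot E_i-\rho\,W\cdot E_i+\rho\,\chi(\mathcal O_{E_i}).$$
It increases the right side by the same amount, because adjunction gives $2\chi(\mathcal O_{E_i})=-(E_i+K)\cdot E_i$.

For $\mathcal G=\mathcal O_X$ the following inequality is contained in [14] and [19].

(2.6) PROPOSITION. *Every locally free sheaf $\mathcal G$ of finite rank on $X$ satisfies*
$$\ell\bigl(\Gamma(\mathcal G)/\Gamma(\mathcal G(-Z))\bigr)\ \ge\ \chi(\mathcal G\otimes\mathcal O_Z).$$

*Proof.* The inclusion $\mathcal G(-Z)\subseteq\mathcal G$ yields an exact sequence of modules of finite length
$$0\to\frac{\Gamma(\mathcal G)}{\Gamma(\mathcal G(-Z))}\to\mathrm H^0(\mathcal G\otimes\mathcal O_Z)\to\mathrm H^1(\mathcal G(-Z))\to\mathrm H^1(\mathcal G)\to\mathrm H^1(\mathcal G\otimes\mathcal O_Z)\to0 .$$
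Thus the length in question equals
$$\chi(\mathcal G\otimes\mathcal O_Z)+h^1(\mathcal G)-h^1(\mathcal G(-Z)).$$

With $f$ and $C$ as in (2.2), multiplication by $f$ gives a map in the opposite direction, and an exact sequence
$$0\to\mathcal G\xrightarrow{\ f\ }\mathcal G(-Z)\to\mathcal G(-Z)\otimes\mathcal O_C\to0 .$$
The last sheaf has no first cohomology, since $C$ is affine. Therefore $\mathrm H^1(\mathcal G)$ maps onto $\mathrm H^1(\mathcal G(-Z))$, and so $h^1(\mathcal G)\ge h^1(\mathcal G(-Z))$. □

## 3. Logarithmic differentials

In this section $N$ is a maximal Cohen-Macaulay $S$-module of rank $r$.

(3.1) *The bundle of $N$.* Let $\mathcal N$ be the double dual of $\pi^*N$. A reflexive sheaf on a regular surface is locally free, so $\mathcal N$ is locally free of rank $r$. It agrees with $N$ on $U$, and it is generated by the image of $N$ outside a finite set of closed points. The composition
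$$N\to\Gamma(\mathcal N)\subseteq\Gamma(U,N)=N$$
is the identity, so $\Gamma(\mathcal N)=N$. We set
$$\gamma=\det\mathcal N\cdot Z .$$

The construction in the next proof is that of Artin and Verdier [5], who worked with rational double points.

(3.2) LEMMA. *One has $\gamma\ge\mu(N)-r$.*

*Proof.* On each $E_i$ pick a closed point at which $N$ generates $\mathcal N$. Choose a finite dimensional $k$-subspace $V\subseteq N$ that maps onto the fiber of $\mathcal N$ at each of these points. For each point, the $r$-tuples in $V^r$ that give a basis of the fiber form a nonempty Zariski open set. These open sets have a common element. It defines an exact sequence
$$0\to\mathcal O_X^{\,r}\to\mathcal N\to\mathcal Q\to0$$
in which the determinant of the first map vanishes on an effective divisor $D$ containing no $E_i$. The sheaf $\mathcal Q$ is an $\mathcal O_D$-module, and $D$ is affine.

Choose $f$ and $C$ by (2.2), with $\Sigma=D\cap E$. Then $C\cap D$ has no closed point, so it is empty. Thus $f$ is a local equation of $Z$ along $D$.

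The stalks of $\mathcal Q$ have projective dimension at most one, so no closed point is associated to $\mathcal Q$. It follows that $f$ is a nonzerodivisor on $\mathcal Q$, and that the sequence
$$0\to\mathcal O_Z^{\,r}\to\mathcal N\otimes\mathcal O_Z\to\mathcal Q/f\mathcal Q\to0$$
is exact. By (2.5), the sheaf $\mathcal Q/f\mathcal Q$ has length $\gamma$. Hence the finitely generated $S$-module $Q=\Gamma(\mathcal Q)$ satisfies $e(f;Q)=\ell(Q/fQ)=\gamma$.

The module $Q'=N/S^r$ embeds in $Q$. The quotient $Q/Q'$ embeds in $\mathrm H^1(X,\mathcal O_X)^r$, and so has finite length. Now (2.3) gives $\ell(Q'/fQ')=\gamma$, whence
$$\mu(N)\le r+\mu(Q')\le r+\gamma .\qquad\square$$

(3.3) *Logarithmic forms.* Let $\Omega_X(\log E)$ be the sheaf of one-forms with logarithmic poles along $E$. At a closed point choose regular parameters $u,v$ such that $E$ is given by $u=0$ or by $uv=0$. A basis of $\Omega_X(\log E)$ is $du/u,\,dv$ in the first case, and $du/u,\,dv/v$ in the second. Thus this sheaf is locally free of rank two, it agrees with $\Omega$ on $U$, and its determinant is $\mathcal O_X(K+E)$.

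Differentiation does not lower the order of vanishing in this sheaf:
$$dh\in\Gamma\bigl(\Omega_X(\log E)(-Z)\bigr)\qquad\text{for every }h\in\mathfrak m. \tag{3.3.1}$$
To see this, let $u^\alpha v^\beta$ be a local equation of $Z$, with $\beta=0$ in the first case. Locally $h=u^\alpha v^\beta w$ with $w$ regular, and
$$dh=u^\alpha v^\beta\Bigl(dw+\alpha w\,\frac{du}u+\beta w\,\frac{dv}v\Bigr).$$

We now set
$$\mathcal F=\Omega_X(\log E)\otimes\mathcal N .$$
In the next computation, the determinant of $\mathcal F$ cancels the canonical class in the Riemann-Roch formula.

(3.4) LEMMA. *For every integer $j$ one has*
$$\chi\bigl(\mathcal F(-jZ)\otimes\mathcal O_Z\bigr)\ \ge\ 2\gamma+2jre .$$

*Proof.* The sheaf $\mathcal F(-jZ)$ has rank $2r$. Using $Z\cdot Z=-e$, we get
$$\det\bigl(\mathcal F(-jZ)\bigr)\cdot Z=r\,(K+E)\cdot Z+2\gamma+2jre .$$
Formula (2.5) therefore yields
$$\begin{aligned}\chi\bigl(\mathcal F(-jZ)\otimes\mathcal O_Z\bigr)&=r\,(K+E)\cdot Z+2\gamma+2jre-r\,(Z+K)\cdot Z\\&=2\gamma+2jre-r\,(Z-E)\cdot Z .\end{aligned}$$
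The divisor $Z-E$ is effective and supported on $E$, so $(Z-E)\cdot Z\le0$ by (2.4). □

(3.5) THEOREM. *The cokernel $H$ of the restriction map*
$$\Omega\otimes_SN\longrightarrow\Gamma(U,\Omega\otimes_SN)$$
*satisfies*
$$\ell(H)\ge2(\mu(N)-r)\qquad\text{and}\qquad\ell(H)\ge2re+4(\mu(N)-r)-n\,\mu(N).$$

*Proof.* Let $L$ be the image of the restriction map, and set $F_j=\Gamma(\mathcal F(-jZ))$. These modules form a chain
$$F_2\subseteq F_1\subseteq F_0\subseteq\Gamma(U,\Omega\otimes_SN).$$
By (2.6) and (3.4),
$$\ell(F_0/F_1)\ge2\gamma\qquad\text{and}\qquad\ell(F_1/F_2)\ge2\gamma+2re. \tag{3.5.1}$$

Since $S=k+\mathfrak m$, the module $L$ is generated by the sections $dh\otimes x$ with $h\in\mathfrak m$ and $x\in N$. Hence (3.3.1) gives $L\subseteq F_1$, and therefore $\mathfrak mL\subseteq F_2$.

The module $F_0/L$ is a submodule of $H$, and it maps onto $F_0/F_1$. Thus $\ell(H)\ge2\gamma$.

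It also maps onto $F_0/(L+F_2)$. The module $(L+F_2)/F_2$ is a quotient of $L/\mathfrak mL$, so its length is at most $\mu(\Omega\otimes_SN)=n\,\mu(N)$. Adding the two inequalities in (3.5.1), we obtain
$$\ell(H)\ \ge\ \ell(F_0/F_2)-n\,\mu(N)\ \ge\ 2re+4\gamma-n\,\mu(N).$$
Both assertions now follow from (3.2). □

## 4. André-Quillen cohomology

It remains to translate Theorem (3.5) into a statement on cotangent cohomology. For $M=S$ the following duality is the one used in [7] and [27].

(4.1) PROPOSITION. *Let $M$ be a maximal Cohen-Macaulay $S$-module of rank $r$ and type $t$, and set $N=\operatorname{Hom}_S(M,\omega)$.*

*Then $N$ is maximal Cohen-Macaulay of rank $r$, with $\mu(N)=t$. The modules $\mathrm D^1(S\,|\,k,M)$ and*
$$\operatorname{Coker}\bigl(\Omega\otimes_SN\to\Gamma(U,\Omega\otimes_SN)\bigr)$$
*have the same finite length.*

*Proof.* The assertions on $N$ are standard properties of the canonical module. So are the relations $M\cong\operatorname{Hom}_S(N,\omega)$ and $\operatorname{Ext}^i_S(N,\omega)=0$ for $i>0$; cf. [10, (3.3.10), (3.3.11)].

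Write $S=P/I$ as in (1.5). The map $I/I^2\to\Omega_{P/k}\otimes_PS$ has cokernel $\Omega$, and it is injective over $U$. Its kernel thus has finite length, and so admits no nonzero map to $M$. By (1.5.1) this gives
$$\mathrm D^1(S\,|\,k,M)\cong\operatorname{Ext}^1_S(\Omega,M).$$
This module has finite length, because $\Omega$ is locally free on $U$.

Since $M\simeq\mathbf R\!\operatorname{Hom}_S(N,\omega)$, adjunction provides a spectral sequence
$$\mathrm E_2^{p,q}=\operatorname{Ext}^p_S\bigl(\operatorname{Tor}^S_q(\Omega,N),\omega\bigr)\Longrightarrow\operatorname{Ext}^{p+q}_S(\Omega,M).$$
For $q\ge1$ the module $\operatorname{Tor}_q^S(\Omega,N)$ has finite length. Hence $\mathrm E_2^{0,1}=0$, and
$$\operatorname{Ext}^1_S(\Omega,M)\cong\operatorname{Ext}^1_S(\Omega\otimes_SN,\omega).$$

By local duality in dimension two [10, (3.5.9)], the Matlis dual of the last module is $\mathrm H^1_{\mathfrak m}(\Omega\otimes_SN)$. This local cohomology module is the cokernel in the statement. □

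The results of Section 1 now follow.

*Proof of Theorem* (1.3). Apply (3.5) to the module $N$ of (4.1). □

*Proof of Theorem* (1.1). If $S$ is regular, then it is a localization of a smooth $k$-algebra, so (ii) and (iv) hold. Clearly (ii) implies (iii).

One has $\Omega^{**}=\Gamma(U,\Omega)$. By (4.1) applied to $M=\omega$, condition (iv) is thus equivalent to $\mathrm D^1(S\,|\,k,\omega)=0$. So (iv) implies (iii) as well.

Assume (iii), and let $M$ have rank $r$ and type $t$. By (4.1), $t$ is the number of generators of a module of rank $r$, so $t\ge r$. The first inequality in (1.3) then forces $t=r$, and the second one becomes
$$0\ge r(2e-n).$$
By (2.4) we have $e\ge n-1$, so $0\ge2e-n\ge n-2$. Therefore $n=2$, and $S$ is regular. □

*Proof of Theorem* (1.2). In the analytic case take $k=\mathbb C$. The completion $\widehat A$ is normal because $A$ is excellent, and $T^1(\widehat A)=0$ by (1.5.2). So in both cases we may assume that $A$ is complete.

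A normal surface singularity is isolated. By Artin's algebraization theorem for isolated singularities [3, (3.8)], there is an isomorphism of $k$-algebras $A\cong\widehat S$, where $S$ is the localization of a finitely generated $k$-algebra at a maximal ideal. The ring $S$ has dimension two, and it is normal by faithfully flat descent. By (1.5.2) we have $T^1(S)=0$. Theorem (1.1) shows that $S$ is regular, and hence so is $A$. □

*Proof of Theorem* (1.4). When $\varphi$ is smooth, the cohomology vanishes with all coefficients.

For the converse, fix $\mathfrak p$, let $k$ be an algebraic closure of $k(\mathfrak p)$, and set $F=B\otimes_Rk$. By (1.5.3) and (1.5.1), the hypothesis gives $T^1(F_{\mathfrak n})=0$ for every maximal ideal $\mathfrak n$ of $F$. The local ring $F_{\mathfrak n}$ is normal. It is therefore regular if its dimension is at most one, and it is regular by (1.1) if its dimension is two. Thus $\varphi$ is flat with smooth fibers, and so is smooth. □

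## 5. Consequences for singularities

In this section $S$ is not regular, $t$ denotes its Cohen-Macaulay type, and $\tau=\dim_kT^1(S)$. The numbers $e$, $n$, $t$, $\tau$ do not change under completion. By the algebraization used in the proof of (1.2), the numerical statements below also hold for formal and analytic germs.

Theorem (1.3) for $M=S$, together with (2.4), gives:

(5.1) *First order deformations.* If $S$ is not Gorenstein, then
$$\tau\ge2(t-1)\ge2 .$$
If $S$ is Gorenstein, then
$$\tau\ge2e-n\ge e-1\ge1 .$$

The same theorem for $M=\omega$, which has rank and type equal to one, gives by (4.1):

(5.2) *Kähler differentials.* The cokernel of $\Omega\to\Omega^{**}$ has length at least $2e-n\ge e-1$. In particular, $\Omega$ is not a maximal Cohen-Macaulay module.

Used together, the two inequalities bound the multiplicity without any Gorenstein hypothesis.

(5.3) *Multiplicity.* If $n\ge4$, then $4e\le(n-2)\tau+2n$.

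*Proof.* The second inequality in (1.3) reads
$$\tau\ge2e-n-(n-4)(t-1),$$
and the first one gives $t-1\le\tau/2$. □

(5.4) *Ordinary double points.* One has $\tau=1$ if and only if $\operatorname{char}k\ne2$ and
$$\widehat S\cong k[[x,y,z]]/(x^2+y^2+z^2).$$

*Proof.* If $\tau=1$, then (5.1) shows that $S$ is Gorenstein with $e=2$. Hence $n=3$ by (2.4), and $\widehat S\cong k[[x,y,z]]/(h)$ with $h\in(x,y,z)^2$. Now
$$T^1(\widehat S)=k[[x,y,z]]/(h,h_x,h_y,h_z)$$
has dimension one precisely when the Hessian matrix of $h$ is invertible at the origin.

In characteristic two that matrix is alternating of odd size, so it is singular. In other characteristics the Morse lemma gives the stated normal form, for which $\tau=1$. □

(5.5) *Sharpness.* The ordinary double point has $e=2$, $n=3$, and $t=1$, so it attains the second bound in (1.3). The complex cone over the rational normal curve of degree $d\ge3$ has $t=d-1$, and $\tau=2d-4$ by [20]. It attains the first bound, which is therefore sharp for every type $t\ge2$.

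The examples of Rim [22] and Schlessinger [24] show that neither normality nor the condition on dimension can be omitted from (1.2).

We close with a global consequence.

(5.6) *Proper surfaces.* Let $Y$ be a normal proper surface over $k$ whose tangent sheaf satisfies $\mathrm H^2(Y,\mathcal T_Y)=0$. If every first order deformation of $Y$ is trivial, then $Y$ is smooth.

*Proof.* The first order deformations of $Y$ are classified by $\operatorname{Ext}^1(\Omega_Y,\mathcal O_Y)$. The local-to-global spectral sequence gives an exact sequence
$$\operatorname{Ext}^1(\Omega_Y,\mathcal O_Y)\to\bigoplus_{y\in\operatorname{Sing}Y}T^1(\mathcal O_{Y,y})\to\mathrm H^2(Y,\mathcal T_Y).$$
The outer terms vanish by hypothesis, and each summand of the middle term is nonzero by (1.1). Hence $\operatorname{Sing}Y$ is empty. □
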